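# Directed percolation with arbitrary edge probabilities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study directed percolation on $\mathbb Z^d$, $d\ge2$, in which the edge from $(x,t)$ to $(y,t+1)$ is open with probability $p(y-x)$. A block construction is obtained with no assumption of symmetry, summability or tail regularity on $p$. The first consequence is that, with one trivial exception, the percolation probability is lower semicontinuous under pointwise convergence of $p$. Thus the critical process dies out, and survival always passes to a finite-range truncation. Secondly, infinite clusters meet whenever the lattice permits, and they are transient in three or more dimensions. Finally, the construction applies to the contact process with arbitrary translation-invariant rates, and to the contact process on quasi-transitive graphs with a height function.

## 1. Introduction

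A block argument reduces the survival of a spatial process to a few likely events in a bounded region. For the contact process and directed percolation, this reduction is due to Bezuidenhout and Grimmett [6], who deduced that the critical process dies out. Bezuidenhout and Gray [5] removed the assumption of symmetry for systems of finite range; see also [15].

Unbounded edges present an obstacle, since a path leaving a box may land arbitrarily far away. Grimmett and Hiemer [12, Section 7] outlined how to control this overshoot when the edge probabilities are summable, aperiodic, invariant under the lattice symmetries, and regular in the tail. Regularity means that the mass beyond distance $\alpha r$ is at most a fixed fraction $\xi<1$ of the mass beyond $r$. The strongest later results known to us are those of Bethuelsen and Namugera [4] for the contact process on $\mathbb Z^m$. They treat symmetric rates comparable to $|x|^{-\alpha}$ with $\alpha>m$, and non-symmetric rates that are $O(|x|^{-\alpha})$ with $\alpha>2m+1$.

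For non-summable systems, survival after truncation has been proved under additional hypotheses in [1, 8, 10]. The undirected version of that problem was settled recently by a different method [14].

The purpose of this paper is to remove all these hypotheses. Section 2 contains the notation and Section 3 the results. In Section 4 we formulate a finite-size criterion involving only time and one spatial coordinate. It is verified in Sections 5 and 6.

The main new step is Lemma 5.4, which turns the overshoot to our advantage. If long edges are likely to occur on a single scale, they may be used for steering. If they are spread over many scales, they give rise to many independent offspring, and hence to a longer-lived process that meets still longer edges. The second alternative cannot persist indefinitely.

Grimmett and Hiemer also proved, for the nearest-neighbour model, that infinite clusters meet and that they are transient when $d\ge3$. Transience at high density was known from [3]. We extend both theorems to arbitrary edge probabilities in Sections 7 and 8. The contact process is treated in Section 9.

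## 2. Notation

Let $d\ge2$. We write a vertex of $\mathbb Z^d$ as $z=(x,t)$ with $x\in\mathbb Z^{d-1}$, and call $t=t(z)$ its *time*. A *kernel* is any function $p:\mathbb Z^{d-1}\to[0,1]$. The directed edge from $(x,t)$ to $(x+s,t+1)$ has *displacement* $s$, and is open with probability $p(s)$, independently of other edges. Both nearest-neighbour models of [12] are of this form, after a linear change of coordinates.

Let $S$ be the support of $p$, and put
$$p(F)=\sum_{s\in F}p(s),\qquad \Lambda=p(\mathbb Z^{d-1}),\qquad \pi=\prod_s\bigl(1-p(s)\bigr).$$
Let $\mathcal L$ be the subgroup of $\mathbb Z^d$ generated by $S\times\{1\}$.

We write $y\to z$ if there is an open directed path from $y$ to $z$, and $y\to\infty$ if there is an infinite one from $y$. For a set $A$, we write $A\to\infty$ if $y\to\infty$ for some $y\in A$. The cluster of $y$ is $C_y=\{z:y\to z\}$, and $C=C_0$. Almost surely, $y\to\infty$ if and only if $C_y$ is infinite; both hold when $\Lambda=\infty$. The *percolation probability* is $\theta(p)=\mathbb P(0\to\infty)$. Different kernels are coupled by attaching one uniform variable to each edge.

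Let $\mathcal F_t$ be generated by the edges whose heads have time at most $t$. A random set $Z$ of vertices with non-negative times is *adapted* if $\{z\in Z\}\in\mathcal F_{t(z)}$ for all $z$. A random vertex $\zeta$, possibly undefined, is adapted if $\{\zeta\}$ is. The *earliest* vertex of a set is that of least time, ties being broken by a fixed enumeration of $\mathbb Z^{d-1}$.

## 3. Principal results

**Theorem 1.** *Let $d\ge2$, and let $p$ be any kernel other than the indicator function of a single point. If $p_n(s)\to p(s)$ for every $s$, then*
$$\liminf_{n\to\infty}\theta(p_n)\ge\theta(p).$$
*If in addition $p_n\le p$ for all $n$, or $\sum_s|p_n(s)-p(s)|\to0$, then $\theta(p_n)\to\theta(p)$.*

The exception is necessary, since $\theta(1_{\{0\}})=1$ while $\theta(r1_{\{0\}})=0$ for $r<1$. Pointwise convergence alone does not give continuity, as $p_n(s)=\frac12 1_{\{|s|>n\}}$ shows. We note two consequences.

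- *Truncation.* We have $\theta(p\,1_{\{|s|\le n\}})\to\theta(p)$ for every kernel. The limit is $1$ if $p$ is not summable.
- *Extinction at criticality.* Let $\{p^r:0\le r\le1\}$ be kernels as in the theorem, with $p^r(s)$ continuous in $r$ for each $s$. Then $\{r:\theta(p^r)=0\}$ is closed. If it is non-empty, $\theta$ vanishes at its supremum $r_{\rm c}$.

The second statement is the conclusion of [12, Section 7], without the symmetry conditions or Conditions I′–III′ imposed there.

The next two theorems extend Theorems 2(a) and 3 of [12].

**Theorem 2.** *Let $p\le p'$ be kernels with the same support, and let $y-y'\in\mathcal L$. Almost surely on the event that $y\to\infty$ for $p$ and $y'\to\infty$ for $p'$, there exists $z$ such that $y\to z\to\infty$ for $p$ and $y'\to z$ for $p'$.*

If $y-y'\notin\mathcal L$, the two clusters lie in different cosets and cannot meet.

**Theorem 3.** *Suppose $\mathcal L$ has rank at least $3$. Almost surely on $\{0\to\infty\}$, the undirected graph formed by the open edges of $C$ contains a transient subgraph of bounded degree. In particular, if $p$ is summable, random walk on $C$ is transient.*

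The rank condition cannot be dropped, because a finite-range kernel of rank two generates a recurrent graph. We do not determine which infinite-range kernels of rank two give transience.

Consider next the contact process on $\mathbb Z^{d-1}$ with recovery rate $1$, in which $x$ infects $x+s$ at rate $\lambda(s)<\infty$ for $s\ne0$. Let $\theta(\lambda)$ be its survival probability from one site.

**Theorem 4.** *Let $\lambda_n$ be summable rates converging pointwise to $\lambda$.*

*(a) If $\lambda$ is summable, then $\liminf\theta(\lambda_n)\ge\theta(\lambda)$. Moreover $\theta(\lambda_n)\to\theta(\lambda)$ if $\lambda_n\le\lambda$ for all $n$ or $\sum_s|\lambda_n(s)-\lambda(s)|\to0$.*

*(b) If $\lambda$ is not summable, then $\theta(\lambda_n)\to1$.*

Thus every summable $\lambda$ is 'resilient' in the language of [4], and every such process dies out at its critical point.

**Theorem 5.** *Let $G$ be a connected, locally finite graph, and $\Gamma$ a group of automorphisms with finitely many vertex orbits. Suppose there is an unbounded integer-valued function $h$ on the vertices such that, for each $\gamma\in\Gamma$, the difference $h(\gamma u)-h(u)$ does not depend on $u$. Then the critical nearest-neighbour contact process on $G$ dies out.*

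Such functions are a variant of the height functions of Grimmett and Li [13]. One exists on every Cayley graph of a group having a finite-index subgroup that maps onto $\mathbb Z$. This includes every infinite, finitely generated, virtually solvable group. Swart [19] proved that the critical contact process dies out on non-amenable Cayley graphs. A finitely generated linear group is virtually solvable or non-amenable [20], so critical extinction holds on the Cayley graphs of all infinite, finitely generated linear groups.

For undirected percolation, the absence of an infinite critical cluster on all quasi-transitive graphs with $p_{\rm c}<1$ is proved in [18], where coordinates of this kind are also used. We do not obtain that generality for the contact process.

## 4. The block construction

In Sections 4–6 we assume that $|S|\ge2$ and $\theta(p)>0$. Fix a coordinate function $h:\mathbb Z^{d-1}\to\mathbb Z$ that is not constant on $S$. For $v\in\mathbb R$ and $W>0$, let
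$$X_v(x,t)=h(x)-vt,\qquad \Sigma(v,W)=\{z:|X_v(z)|\le W\}.$$
We begin with two lemmas on trials that may overlap in time.

**Lemma 4.1.** *Let $\zeta_1,\dots,\zeta_k$ be adapted vertices. For each possible value $z$ of $\zeta_i$, let $E_i(z)$ be an event of probability at most $\delta$, depending only on a set $R_i(z)$ of edges with tails at times $t(z)$ or later. If the sets $R_i(\zeta_i)$ are almost surely disjoint, then*
$$\mathbb P\bigl(\text{for every } i,\ \zeta_i\text{ is defined and }E_i(\zeta_i)\text{ occurs}\bigr)\le\delta^k .$$

*Proof.* Put $m_i(t)=\mathbb P(E_i(z)\mid\mathcal F_t)$ if $\zeta_i=z$ with $t(z)\le t$, and $m_i(t)=\delta$ otherwise. Condition on $\mathcal F_t$. The factors $m_i(t+1)$ for which $\zeta_i$ has already appeared depend on disjoint sets of edges, and have means $m_i(t)$. The other factors are at most $\delta$. Hence $\prod_i m_i(t)$ is a supermartingale, and it starts at or below $\delta^k$. It converges to $1$ on the event in question. $\square$

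**Lemma 4.2.** *Let $R$ be a finite set of edges with tails at non-negative times, each open with positive probability. There exists $c>0$ such that, for every adapted set $Z$ and every $N>0$,*
$$\mathbb P\bigl(|Z|\ge N,\text{ and there is no }z\in Z\text{ with all edges of }z+R\text{ open}\bigr)\le e^{-cN}.$$

*Proof.* Let $\alpha$ be the probability that all edges of $R$ are open. Choose $m\ge1$ such that each translate of $R$ meets at most $m$ translates. Go through $Z$, earliest first, and retain $z$ whenever $z+R$ is disjoint from the translates already retained. The retained vertices are adapted, and there are at least $\lceil N/m\rceil$ of them if $|Z|\ge N$. Lemma 4.1 gives the bound $(1-\alpha)^{N/m}$. $\square$

Given a finite set $A$ of vertices at time $0$, we call $z+A$ the *seed at $z$*. We say that $A$ *reaches* this seed *within* $D$ if each vertex of $z+A$ is the endpoint of an open path from $A$ lying in $D$. Connections are always concatenated by taking the earliest suitable seed, which is adapted, and using the independence of the later edges.

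We use two kinds of seed.

- If $\pi=0$, let $A=\{0\}$, $a=w=0$ and $R=\varnothing$.
- If $\pi>0$, Lévy's zero–one law gives $\mathbb P(0\to\infty\mid\mathcal F_t)\to1$ on $\{0\to\infty\}$. We may therefore choose an integer $a\ge1$ and a finite set $A$, with $\mathbb P(A\to\infty)$ as close to $1$ as we wish, such that $C\supseteq(0,a)+A$ with positive probability. Let $R$ consist of the edges of one path of positive probability from $0$ to each vertex of $(0,a)+A$. Let $w$ be the maximum of $|h|$ on these paths.

A vertex $z$ *sprouts* if all edges of $z+R$ are open. It then reaches the seed at $z+(0,a)$, by paths along which $X_v$ differs from $X_v(z)$ by at most $w+|v|a$.

Set $M=500$. We call $p$ *$\epsilon$-steerable with seed $A$* if there exist $v\in\mathbb R$ and $W,H>0$ with the following property. For each choice of sign, with probability exceeding $1-\epsilon$, the set $A$ reaches within $\Sigma(v,MW)$ the seed at some $z$ satisfying
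$$W\le\pm X_v(z)\le MW,\qquad H\le t(z)\le MH. \tag{4.1}$$
We refer to these events as the *right* and *left moves*. Each is a countable union of events depending on finitely many edges. Its probability is therefore lower semicontinuous under pointwise convergence of the kernel.

**Lemma 4.3.** *There is a function $\rho$, with $\rho(\epsilon)\to0$ as $\epsilon\downarrow0$, such that any kernel that is $\epsilon$-steerable with seed $A$ satisfies $\mathbb P(A\to\infty)\ge1-\rho(\epsilon)$.*

*Proof.* For $|i|\le j$ with $i+j$ even, define
$$V_{i,j}=\{|X_v-iW|\le MW,\ jMH\le t<(j+1)MH\},$$
$$D_{i,j}=\{|X_v-iW|\le(2M+1)W,\ jMH\le t<(j+2)MH\}.$$
Start from the seed at some $z\in V_{i,j}$, and let $i'=i\pm1$. Make a right move if the current seed has $X_v\le i'W$, and a left move otherwise. Repeat until the time is at least $(j+1)MH$. After each move $|X_v-i'W|\le MW$, and at most $M$ moves are needed. Hence, with probability at least $1-2M\epsilon$, the seed at $z$ reaches seeds at vertices of both $V_{i-1,j+1}$ and $V_{i+1,j+1}$ within $D_{i,j}$.

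Let $\zeta_{0,0}=0$. For $j\geq 1$, let $\zeta_{i,j}$ be the earliest vertex of $V_{i,j}$ whose seed is reached by $A$. Call $(i,j)$ *blocked* if $\zeta_{i,j}$ is defined and the preceding event fails for it. Each $D_{i,j}$ meets at most $b=3(8M+5)$ of these regions. By Lemma 4.1, any $k$ given sites are all blocked with probability at most $(2M\epsilon)^{k/b}$, provided $2M\epsilon\le1$.

Let $\mathcal K$ be the set of sites accessible from $(0,0)$ by steps $(\pm1,1)$ through sites at which $\zeta$ is defined. We apply the contour argument of [9]. View the sites as a quadrant of the square lattice. If $\mathcal K$ is finite, its outer boundary is a dual circuit through a fixed edge next to the origin. There are at most $3^m$ such circuits of length $m$. Half the edges of the circuit separate a site of $\mathcal K$ from one of its successors, so the circuit determines at least $m/4$ blocked sites. Therefore
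$$\mathbb P(\mathcal K\text{ is finite and meets row }j)\le\sum_{m\ge\max\{4,j\}}\bigl(3(2M\epsilon)^{1/(4b)}\bigr)^m. \tag{4.2}$$
Take $j=0$, and note that $A\to\infty$ if $\mathcal K$ is infinite. $\square$

The next two sections prove the converse.

**Proposition 4.4.** *If $|S|\ge2$ and $\theta(p)>0$, then for every $\epsilon>0$ the kernel $p$ is $\epsilon$-steerable with a seed of one of the two kinds above.*

## 5. Tubes and long edges

The seed $A$ is fixed in this section. Let $W>0$ satisfy $W\ge w+|v|a$, and let $H\ge a$ be a positive integer. Write $Z=Z(v,W,H)$ for the set of vertices with $H\le t<2H$ that can be reached from $A$ by open paths in $\Sigma(v,W)$. We call $(v,W,H,N)$ a *$\delta$-tube* if
$$\mathbb P(|Z|\ge N)\ge1-\delta .$$
For a set $F$ of displacements, let $Z_F$ be the set of heads of open edges with tail in $Z$ and displacement in $F$.

**Lemma 5.1.** *There exists $c>0$, depending only on $p$ and $R$, such that for $N>0$ and $F\subseteq\{s:|h(s)-v|>2W\}$,*
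$$\mathbb P(|Z|\ge N,\text{ no vertex of }Z\text{ sprouts})\le e^{-cN},\tag{5.1}$$
$$\mathbb P(|Z|\ge N,\text{ no vertex of }Z_F\text{ sprouts})\le2e^{-cNp(F)}.\tag{5.2}$$

*Proof.* The first bound is Lemma 4.2. The edges defining $Z_F$ end outside the strip, so they are independent of $Z$. If $\pi=0$, every vertex sprouts, and (5.2) holds with $c=1$.

Suppose $\pi>0$, and condition on $Z$. Let $\mu(y)\le\Lambda$ be the sum of the probabilities of the relevant edges with head $y$. The events $\{y\in Z_F\}$ are independent, with probabilities at least $1-e^{-\mu(y)}\ge\mu(y)/(1+\Lambda)$. On $\{|Z|\ge N\}$, the conditional mean of $|Z_F|$ is therefore at least $m=Np(F)/(1+\Lambda)$. By the Chernoff bound, $|Z_F|<m/2$ with conditional probability at most $e^{-m/8}$. Now apply Lemma 4.2 to the adapted set $Z_F$. $\square$

A move to one side, together with a move that stays near the axis, is enough for steering.

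**Lemma 5.2.** *Let $Y,H>0$. Suppose each of the following has probability exceeding $1-\epsilon$: the set $A$ reaches within $\Sigma(v,3Y)$ the seed at some $z$ with $H\le t(z)\le3H$ and*

*(i) $|X_v(z)|\le Y/10$;*

*(ii) $Y/2\le X_v(z)\le3Y$.*

*Then $p$ is $\epsilon$-steerable. The same holds with $-X_v$ in (ii).*

*Proof.* Let $v'=v+Y/(8H)$. The seed in (i) has $-Y\le X_{v'}\le-Y/40$, and that in (ii) has $Y/8\le X_{v'}\le3Y$. The paths lie in $\Sigma(v',4Y)$. Thus (4.1) holds with slope $v'$ and $W=Y/40$. The other case is symmetric. $\square$

**Lemma 5.3.** *Given $\delta,W>0$ and $V\ge0$, there exists $H_0$ with the following property. If $|v|\le V$, $H\ge H_0$, and $(v,W,H,H)$ is a $\delta$-tube, then $p$ is $3\delta$-steerable.*

*Proof.* Choose $s_1,s_2\in S$ with $h(s_1)\ne h(s_2)$, and let $Y=20W+V+|h(s_1)|+|h(s_2)|$. For one of the two values of $i$ we have $|h(s_i)-v|\ge\frac12$. There is then a positive integer $m\le2Y+1$ with $Y\le m|h(s_i)-v|\le2Y$.

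Let $R'$ consist of $m$ successive edges of displacement $s_i$, followed by a translate of $R$. Only finitely many sets $R'$ arise as $v$ varies. For large $H$, Lemma 4.2 applied to $R$ and $R'$ shows that events (i) and (ii) of Lemma 5.2, with the appropriate sign, each have probability at least $1-2\delta$. $\square$

There follows the main lemma. The recursive use of separated offspring is similar in spirit to the renormalization of Athreya and Swart [2] on the hierarchical group.

**Lemma 5.4.** *For $0<\delta\le\frac14$ there exists $K_0$, depending only on $\delta$ and the constant $c$ of Lemma 5.1, with the following property. If $(v,W,H,N)$ is a $\delta$-tube with*
$$N\ge K_0,\qquad N\,p\bigl(\{s:|h(s)-v|\ge20W\}\bigr)>2K_0,$$
*then $p$ is $4\delta$-steerable.*

*Proof.* Choose $\kappa$ with $2e^{-c\kappa}\le\delta$. Choose $k_0\ge2$ with $\sum_{k\ge k_0}k^{30}2^{-k}\le\delta/2$, and put $k_j=k_0+j$. Take $K_0\ge\kappa$ so large that
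$$(2k_j+10)\kappa\le\tfrac14 2^jK_0\quad(j\ge0),\qquad \sum_{j\ge0}2k_j^{31}\exp\Bigl(-\frac{c\,2^jK_0}{4k_j}\Bigr)\le\frac\delta2. \tag{5.3}$$
Replacing $(h,v)$ by $(-h,-v)$ if necessary, we may find a *finite* set $S_0\subseteq S$ such that $Nm(20W)\ge K_0$, where
$$m(Y)=p\bigl(\{s\in S_0:h(s)-v\ge Y\}\bigr).$$

Suppose that $p$ is not $4\delta$-steerable. We shall construct $\delta_j$-tubes $(v,W_j,H_j,N_j)$, beginning with the given one, such that $W_j\to\infty$ and
$$\delta_j\le2\delta,\qquad N_j\ge K_0,\qquad N_j\,m(20W_j)\ge2^jK_0. \tag{5.4}$$
This is a contradiction, since $m(Y)=0$ for large $Y$. Assume the $j$th tube has been found. We drop the suffix from $W_j,H_j,N_j,k_j$, and write $Q=Nm(20W)$.

*Step 1: no single scale is heavy.* For $i\ge0$, define the *shell*
$$F_i=\{s\in S_0:2^i\cdot20W\le h(s)-v<2^{i+1}\cdot20W\},$$
and call $Np(F_i)$ its *weight*. Suppose some shell has weight at least $\kappa$, and put $Y=2^i\cdot20W$. A sprouting vertex of $Z$ gives a seed with $|X_v|\le2W$. A sprouting vertex of $Z_{F_i}$ gives a seed with $Y-2W\le X_v\le2Y+2W$. By Lemma 5.1, both events of Lemma 5.2 have probability at least $1-3\delta$, contrary to our supposition. Hence every shell has weight less than $\kappa$.

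*Step 2: grouping the shells.* Starting from $F_0$, collect consecutive shells until their total weight first reaches $Q/(4k)$. Omit the next shell, and repeat. This produces groups $G_1,\dots,G_k$, and uses total weight at most $Q/4+2k\kappa$, which is at most $Q/2$ by (5.3). Let $Y\ge40W$ be the upper endpoint of the last shell of $G_k$. There are ten shells between $Y$ and $2^{10}Y$, so (5.3) gives
$$Nm(2^{10}Y)\ge Q-\tfrac14Q-(2k+10)\kappa\ge\tfrac12Q. \tag{5.5}$$

*Step 3: offspring.* Call the seed at the origin *good* if $|Z|\ge N$. Its *$l$th child* is the earliest seed sprouted by a vertex of $Z_{G_l}$, if there is one. Call the seed *barren* if it is good but has no good child. These definitions extend to all seeds by translation.

If $G_l$ covers the range $Y_l\le h(s)-v<Y_l'$, then the goodness of the $l$th child depends only on later edges in the region
$$Y_l-3W\le X_v\le Y_l'+3W.$$
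These regions are disjoint, since $Y_{l+1}=2Y_l'\ge Y_l'+40W$. By (5.2) and Lemma 4.1,
$$\mathbb P(\text{barren})\le2ke^{-cQ/(4k)}+(2\delta)^k\le 2ke^{-cQ/(4k)}+2^{-k}=:\beta_j .$$

The seed at the origin has at most $k^{30}$ potential descendants in generations $0,\dots,29$, each at an adapted vertex. With probability at least $1-\delta_j-k^{30}\beta_j$, it is good and none of these is barren. There is then a line of descent consisting of good seeds at $z_0=0,z_1,\dots,z_{30}$.

*Step 4: the next tube.* The increments $t(z_{g+1})-t(z_g)$ lie in $[H,3H]$. Hence at least four of the $t(z_g)$ lie in $[15H,30H]$. Each such seed contributes at least $N$ vertices in the time interval $[t(z_g)+H,\,t(z_g)+2H)$. These intervals are disjoint and contained in $[16H,32H)$. All the paths involved satisfy $|X_v|\le30(Y+2W)+W\le32Y$.

We may therefore take
$$W_{j+1}=32Y,\quad H_{j+1}=16H,\quad N_{j+1}=4N,\quad \delta_{j+1}=\delta_j+k^{30}\beta_j .$$
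The choices of $k_0$ and $K_0$ ensure that $\delta_{j+1}\le2\delta$. Since $20W_{j+1}\le2^{10}Y$, inequality (5.5) gives $N_{j+1}m(20W_{j+1})\ge2Q$. Thus (5.4) holds for $j+1$, and $W_{j+1}\ge2W_j$. $\square$

## 6. Proof of Theorem 1

We combine the lemmas of Section 5 with the exit estimate of [6]. Balancing exits by tilting the box is an idea of [5]; compare also [17].

*Proof of Proposition 4.4.* Suppose first that $\pi=0$, so that $A=\{0\}$. If $\prod_{s:h(s)=v}(1-p(s))=0$ for some $v$, there is almost surely an infinite open path from $0$ on which $X_v=0$. Lemma 5.3 then applies for every $\delta$. Otherwise $\Lambda=\infty$, while every level set of $h$ has finite mass. The origin has infinitely many open edges, so $(0,W,1,K_0)$ is a $\delta$-tube for large $W$. Since $p(\{|h|\ge20W\})=\infty$, Lemma 5.4 applies.

Now suppose $\pi>0$, and fix $0<\eta\le\frac1{16}$. We show that $p$ is $16\eta$-steerable. Make the following choices in order.

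1. Choose $A$ with $\mathbb P(A\to\infty)>1-\eta^4/4$. Let $\tau$ be the first time at which the cluster of $A$ has no vertex.
2. Let $K_0$ be given by Lemma 5.4 with $\delta=4\eta$. Choose an integer $K>\max\{4K_0,2\Lambda K_0\}$ for which the bound of Lemma 4.2, with $N=K$, is at most $\eta$.
3. Choose an integer $n\ge10a$ with $\mathbb P(n\le\tau<\infty)\le\pi^{4K}\eta^4/4$.
4. Choose $L>20w$ such that the event
$$E=\{A\to\infty,\text{ and }|h|\le L/2\text{ on the cluster of }A\text{ up to time }4n\}$$
has probability at least $1-\eta^4/2$.

Put $V=L/(2n)$. For $|v|\le V$ we have $w+|v|a\le L/10$.

For $|v|\le V$ and an integer $T\ge n$, consider the box $\Sigma(v,L)\cap\{0\le t<T\}$. Let $D$ be the set of vertices reached from $A$ by open paths in the box. An *exit* is a vertex outside the box that is the head of an open edge with tail in $D$. There are four classes of exit:
$$\text{top: }|X_v|\le L,\qquad\text{right: }L<X_v\le100L,\qquad\text{left: }-100L\le X_v<-L,\qquad\text{far: }|X_v|>100L .$$
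Call a class *likely* at $(v,T)$ if the probability that it has at most $K$ members is less than $\eta$.

We claim that some class is always likely. Let $J$ be the total number of exits. On $E$, the cluster of $A$ lies in $\Sigma(v,L)$ up to time $n$, so some vertex at time $n$ belongs to $D$ or is an exit. This last event, and $J$, depend only on edges with tails in the box. Given those edges, the probability that no open edge leaves any exit is $\pi^J$, and in that case the cluster of $A$ is finite. Hence
$$\mathbb P(J\le4K)\le\mathbb P(E^{\rm c})+\pi^{-4K}\,\mathbb P(n\le\tau<\infty)<\eta^4. \tag{6.1}$$
The size of each class is an increasing function of the configuration. The claim follows by the Harris–FKG inequality.

When $T=n$, there are only top exits on $E$, so the top class is likely. Let $T(v)\le\infty$ be the least $T>n$ at which it is not. Let $H_0\ge n$ be an integer as in Lemma 5.3, with $\delta=\eta$ and $W=L$. There are three cases.

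*Case 1: $T(v)>2H_0$ for some $v$.* With probability at least $1-\eta$, an open path in $\Sigma(v,L)$ joins $A$ to time $2H_0$. Thus $(v,L,H_0,H_0)$ is an $\eta$-tube, and Lemma 5.3 applies.

Assume henceforth that $T(v)\le2H_0$ for all $v$. The top class is likely at $(v,T(v)-1)$. By Lemma 4.2, with probability at least $1-2\eta$, the set $A$ reaches within $\Sigma(v,1.1L)$ a seed at time $T(v)-1+a$ with $|X_v|\le1.1L$. We call this the *top move*.

*Case 2: the far class is likely at $(v,T(v))$ for some $v$.* Let $F=\{s:|h(s)-v|>99L\}$ and $N=K/(2p(F))$. Given $D$, the mean number of far exits is at most $|D|p(F)$. On $\{|D|<N\}$, Markov's inequality shows that there are at most $K$ far exits with conditional probability at least $\frac12$. Hence $\mathbb P(|D|<N)\le2\eta$.

Make a top move, and consider the translate of the box based at the new seed. We find that $(v,3L,H,N)$ is a $4\eta$-tube, where $H=T(v)-1+a$. Since $N\ge K/(2\Lambda)>K_0$ and $Np(F)=K/2>2K_0$, Lemma 5.4 applies.

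*Case 3: for every $v$, the left or right class is likely at $(v,T(v))$.* On $E$, the cluster of $A$ satisfies $X_V\le L/2$ up to time $4n$, and $X_V<-L$ at time $4n$. There are then no right exits for $v=V$, so the left class is likely there. Similarly, the right class is likely for $v=-V$.

Subdividing $[-V,V]$ finely, we find $v,v'$ with $|v-v'|(2H_0+a)\le L/10$ such that the left class is likely at $(v,T(v))$ and the right class at $(v',T(v'))$. Let $T=\max\{T(v),T(v')\}$. Apply Lemma 4.2 to these two classes, and use the top move of the slope attaining the maximum. For each of the following conditions, with probability at least $1-2\eta$, the set $A$ reaches within $\Sigma(v,101L)$ a seed at time at most $2T$ satisfying that condition:
$$X_v\le-0.8L;\qquad X_v\ge0.8L;\qquad |X_v|\le1.2L\ \text{ and }\ t\ge T.$$
Concatenate three moves of the first kind, or three of the second, with one of the third. This gives (4.1) with $W=L$ and $H=T$, with probability at least $1-8\eta$. $\square$

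*Proof of Theorem 1.* We may assume $\theta(p)>0$ for the first assertion, and then $|S|\ge2$. Given $\epsilon>0$, take $A$ from Proposition 4.4. For large $n$, the kernel $p_n$ is also $\epsilon$-steerable with seed $A$.

Let $B$ be the event that the origin reaches some seed. Lemma 4.2 with $Z=C$ gives $\mathbb P_p(B)\ge\theta(p)$, and the probability of $B$ is lower semicontinuous in the kernel. By Lemma 4.3,
$$\liminf_n\theta(p_n)\ge(1-\rho(\epsilon))\liminf_n\mathbb P_{p_n}(B)\ge(1-\rho(\epsilon))\,\theta(p).$$
Let $\epsilon\downarrow0$.

The reverse inequality is immediate if $p_n\le p$ or $\Lambda=\infty$. If $\Lambda<\infty$, the coupled clusters for $p$ and $p_n$ differ by time $m$ with probability at most $\sum_{j<m}\Lambda^j\sum_s|p_n(s)-p(s)|$. Hence, under $\ell^1$ convergence, $\limsup\theta(p_n)$ is at most the $p$-probability of reaching time $m$. Let $m\to\infty$. $\square$

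## 7. Proof of Theorem 2

We first reduce Theorems 2 and 3 to finite range. Both are trivial or vacuous unless $|S|\ge2$ and $\theta(p)>0$. Fix $s_0\in S$. The map $(x,t)\mapsto(x-ts_0,t)$ takes $\mathcal L$ onto the product of $\mathbb Z$ with the lattice generated by $S-S$. We may thus assume that $S-S$ generates $\mathbb Z^{d-1}$, where $d\ge2$ is now the rank of $\mathcal L$.

By Theorem 1, for large $k$ the kernel $q=(1-k^{-1})\,p\,1_{\{|s|\le k\}}$ has $\theta(q)>0$. For large $k$ the differences of its support also generate $\mathbb Z^{d-1}$. By Lévy's zero–one law, every infinite cluster for $p$ or $p'$ almost surely contains a vertex joined to infinity by a $q$-open path. It therefore suffices to prove both theorems with $p=p'=q$, and we work with $q$ from now on.

**Lemma 7.1.** *Let $\tau$ be the first time at which $C$ has no vertex. For some $\gamma>0$,*
$$\mathbb E(e^{\gamma\tau};\tau<\infty)<1.$$

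*Proof.* We use the restart argument of [9]. Apply Proposition 4.4 with small $\epsilon$. A trial at $z$ succeeds if $z$ sprouts and the set $\mathcal K$ constructed from the new seed is infinite. Success has positive probability and implies $z\to\infty$. Failure is detected at a stopping time, which has an exponential tail on the event of failure, by (4.2).

After each failure, begin a new trial at a current vertex of $C$, if one exists. On $\{\tau<\infty\}$, the time $\tau$ is at most the total duration of the failed trials. This is a geometric sum of variables with exponential tails. Since $\mathbb P(\tau<\infty)<1$, the claim holds for small $\gamma$. $\square$

The next lemma says that an infinite cluster can follow any straight line from an open set of directions. The regeneration used in its proof is of the type found in [7, 11].

**Lemma 7.2.** *There is a non-empty open set $U\subseteq\mathbb R^{d-1}$ with the following property. For $u\in U$ and any vertex $z_0$, on $\{z_0\to\infty\}$ one may choose an infinite open path $(x_t,t)$ from $z_0$, measurably in $u$ and the configuration, such that*

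*(a) $|x_t-ut|=O(\log t)$ almost surely;*

*(b) $\displaystyle\lim_{K\to\infty}\limsup_{N\to\infty}\frac1N\,\mathbb E\bigl(\#\{t\le N:|x_t-ut|>K\};\,z_0\to\infty\bigr)=0$.*

*Proof.* Write $\overline{\mathbb P}=\mathbb P(\,\cdot\mid0\to\infty)$. A *rule* consists of an integer $n\ge1$ and a choice of one element from each non-empty finite set of vertices at time $n$. Let $\zeta_1$ be the element chosen from the part of $C$ at time $n$. If $C_{\zeta_k}$ is finite, let $\zeta_{k+1}$ be the first vertex of $C$ at the time when $C_{\zeta_k}$ becomes extinct. Let $\Delta$ be the first $\zeta_k$ joined to infinity.

The vertex $\Delta$ exists almost surely on $\{0\to\infty\}$. By Lemma 7.1,
$$\mathbb E\bigl(e^{\gamma(t(\Delta)-n)};\,0\to\infty\bigm|\mathcal F_n\bigr)\le c_1, \tag{7.1}$$
where $c_1$ does not depend on the rule. The event $\{\Delta=z\}$ is the intersection of $\{z\to\infty\}$ with the $\mathcal F_{t(z)}$-measurable event that $z$ is one of the $\zeta_k$. Hence, under $\overline{\mathbb P}$, the future configuration seen from $\Delta$ is independent of $\Delta$ and has law $\overline{\mathbb P}$.

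We claim that the mean vectors $\overline{\mathbb E}\Delta$ of the rules span $\mathbb R^d$. Let $\phi$ be a linear form vanishing on them all. Take distinct $s,s'$ in the support of $q$, and put $b=(ns,n)$ and $b'=(ns',n)$. Since $q<1$, the event $B$ that the part of $C$ at time $n$ is exactly $\{b,b'\}$ has positive probability. Consider two rules that differ only in choosing $b$ or $b'$ from this set. Their outcomes $\Delta,\Delta'$ agree off $B$, so
$$\mathbb E\bigl(\phi(\Delta-\Delta');\,0\to\infty\bigm|B\bigr)=0 .$$

If both $b$ and $b'$ are joined to infinity, then $\Delta-\Delta'=b-b'$. This has conditional probability at least $\theta(q)^2$. If exactly one of them is, then both $\Delta$ and $\Delta'$ are its descendants. By (7.1) and the finite range, that case contributes a quantity bounded uniformly in $n$. Therefore $n\,\theta(q)^2|\phi(s-s',0)|$ is bounded, and $\phi(s-s',0)=0$. So $\phi$ vanishes on $\mathbb R^{d-1}\times\{0\}$. Every mean vector has positive time coordinate, whence $\phi=0$.

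Choose $d$ rules with linearly independent means $(t_iu_i,t_i)$. Let $U$ be the interior of the simplex with vertices $u_1,\dots,u_d$. For $u\in U$, there exists $\sigma>0$ such that
$$\min_i e\cdot t_i(u_i-u)\le-\sigma\quad\text{for every unit vector }e .$$
Write $Y(x,t)=x-ut$. Condition on $z_0\to\infty$, and obtain $z_{k+1}$ by applying at $z_k$ the first rule $i$ that minimizes $Y(z_k)\cdot t_i(u_i-u)$. Put $Y_k=Y(z_k)$.

The $z_k$ form a Markov chain whose increments have uniformly exponential tails. The inequality $|y+y'|-|y|\le y\cdot y'/|y|+|y'|^2/(2|y|)$ shows that $|Y_k|$ has drift at most $-\sigma/2$ outside a bounded set. For small $\beta>0$, a Taylor expansion gives
$$\mathbb E\bigl(e^{\beta|Y_{k+1}|}\bigm|z_0,\dots,z_k\bigr)\le(1-\beta\sigma/4)\,e^{\beta|Y_k|}+c_2 .$$
Hence $\sup_k\mathbb Ee^{\beta|Y_k|}<\infty$.

Join consecutive $z_k$ by open paths. The $k$th piece has duration $T_k=t(z_{k+1})-t(z_k)\ge1$, and on it $|Y|\le|Y_k|+c_3T_k$. This bound has an exponential tail, uniformly in $k$. Part (a) follows by the Borel–Cantelli lemma. Part (b) follows by summing $\mathbb E(T_k;\,|Y_k|+c_3T_k>K)$ over $k\le N-t(z_0)$. $\square$

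*Proof of Theorem 2.* Fix $u\in U$, and construct the paths of Lemma 7.2 from $y$ and $y'$. By part (b) and Fatou's lemma, almost surely on the event that both clusters are infinite, there exists $K$ such that both paths are within $K$ of $ut$ at infinitely many common times $t$.

At each such time, $C_y$ and $C_{y'}$ contain vertices within distance $2K$ of each other, and this condition is $\mathcal F_t$-measurable. The difference of the two vertices is a sum of terms $s-s'$ with $s,s'$ in the support of $q$. Given $\mathcal F_t$, they therefore have a common descendant joined to infinity with probability at least some $c(K)>0$. Lévy's zero–one law completes the proof. $\square$

## 8. Proof of Theorem 3

We retain the reduction of Section 7, so that $d\ge3$. A connected, locally finite graph is transient if it carries a unit flow $f$ from a vertex to infinity with $\sum_ef(e)^2<\infty$ [16]. We obtain such a flow by averaging over directions.

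Let $\Gamma_u$ be the path of Lemma 7.2 from the origin. By Fubini's theorem, almost surely on $\{0\to\infty\}$, part (a) of that lemma holds for almost every $u\in U$. There are then a number $K$ and a set $U'\subseteq U$ of positive Lebesgue measure such that, for all $u\in U'$ and $t\ge0$, the path $\Gamma_u$ satisfies $|x_t-ut|\le K\log(t+2)$.

Let $f(e)$ be the proportion of $u\in U'$ for which $\Gamma_u$ uses $e$. This is a unit flow in $C$. The edges from time $t$ to time $t+1$ carry total flow $1$. If $e$ has tail $(x,t)$ with $t\ge1$, every $u$ contributing to $f(e)$ lies within $K\log(t+2)/t$ of $x/t$. Hence, for some finite random $K'$,
$$\sum_ef(e)^2\le1+K'\sum_{t\ge1}\Bigl(\frac{\log(t+2)}t\Bigr)^{d-1}<\infty .$$
Thus the infinite $q$-cluster, which has bounded degree, is transient. The same flow serves for any locally finite graph containing it. $\square$

## 9. The contact process

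We use the graphical representation on $\mathbb Z^{d-1}\times\mathbb R$, with recovery marks and infection arrows. A point is adapted if its time is a stopping time and its position is known at that time. A *cell* is a set $\{x\}\times[k,k+1)$ with $k\in\mathbb Z$.

*Proof of Theorem 4.* (a) Assume $\theta(\lambda)>0$, and put $\Lambda=\sum_s\lambda(s)$. Let $h$ be a coordinate that does not vanish identically on the support of $\lambda$. An arrow of displacement $s$ changes $X_v$ by $h(s)$, which replaces $h(s)-v$ throughout. The sizes of $Z$ and $D$ are now their total lengths.

Choose $A$ and $a$ as in the case $\pi>0$. A point sprouts if it infects the corresponding translate of $A$ after time $a$, using only the translate of a fixed finite set of sites. Move probabilities are again lower semicontinuous in the rates, because each move is an increasing union of events in bounded regions. The proof of Theorem 1 now applies with the following four changes.

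1. In Lemma 4.1, use the same product at the successive stopping times $t(\zeta_i)$. Between these times, its non-constant factors are driven by disjoint parts of the Poisson processes. Lemma 4.2 holds with $|Z|$ replaced by the number of cells met by $Z$, on using the first point of $Z$ in each cell. A set of length $N$ meets at least $N$ cells.

2. In Lemma 5.1, given $Z$, the relevant arrows form a Poisson process of total mean $|Z|\lambda(F)$, with mean at most $\Lambda$ in each cell. We count the cells that receive an arrow.

3. In Lemma 5.3, choose $s$ in the support with $h(s)\ne0$. Take $Y=20(W+V)+|h(s)|$ and $m$ with $Y\le m|h(s)|\le2Y$. Replace $R'$ by the event that the infection travels along $m$ arrows of displacement $s$ in unit time, and then sprouts.

4. In Section 6, exits are the heads of arrows from $D$ that land outside the box, together with the points where a time-line of $D$ leaves the box. The latter are classed as top, left or right according to the face crossed. The size of a class is the number of cells it meets.

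It remains to justify (6.1) in this setting. Condition on the marks and arrows inside the box. Let $I$ be the number of time-lines leaving it, plus the conditional mean number of exit arrows. By the estimate in item 2, there exists $I_0=I_0(K,\eta,\Lambda)$ such that, on $\{I>I_0\}$, the exits meet at most $4K$ cells with conditional probability at most $\eta^4/8$.

A time-line that has left the box never re-enters it. Hence, on $\{I\le I_0\}$, with conditional probability at least $(e(1+\Lambda))^{-I_0}$, there is no exit arrow and each departing line recovers before emitting an arrow. The process then dies out. We choose $n$ with this constant in place of $\pi^{4K}$, and (6.1) follows.

(b) Choose a coordinate $h$ with $\lambda(\{h\ne0\})=\infty$. Take $A=\{0\}$ and $a=w=0$, so that every point is a seed. Lemma 5.1 then holds with $c=1$, and the conditions $N\ge K_0$ and $H\in\mathbb Z$ are not needed in Lemma 5.4.

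If $e^{-2H}\ge1-\delta$, then $(0,\frac1{20},H,H)$ is a $\delta$-tube, since it suffices that the origin does not recover by time $2H$. Choose a finite set $F\subseteq\{h\ne0\}$ with $H\lambda(F)>2K_0$. By Lemma 5.4, the rates $\lambda1_F$ are $4\delta$-steerable with seed $\{0\}$. So are the rates $\lambda_n$ for large $n$. Lemma 4.3 gives $\liminf\theta(\lambda_n)\ge1-\rho(4\delta)$, and we let $\delta\downarrow0$. $\square$

*Proof of Theorem 5.* Suppose the process survives at some infection rate. Fix a vertex $o$, and normalize $h(o)=0$. Choose a finite set $A$ of vertices with survival probability close to $1$, as in Section 4. The seeds are the sets $\gamma A\times\{t\}$ with $\gamma\in\Gamma$, based at $(\gamma o,t)$. Their displacements in $X_v(u,t)=h(u)-vt$ add under concatenation, by the hypothesis on $h$.

For each vertex $u$, choose $\gamma_u\in\Gamma$ with $\gamma_uo$ at bounded distance from $u$. Say that $(u,t)$ sprouts if it infects all of $\gamma_uA$ at time $t+1$, within a ball of fixed large radius about $u$. This has probability bounded away from $0$, and the degrees are bounded, so Lemma 4.2 holds.

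Since $h$ is unbounded, some $\gamma_*\in\Gamma$ has $h(\gamma_*o)\ne0$. In Lemma 5.3, we send the infection along translates of a fixed path from $o$ to $\gamma_*o$, through the vertices $\gamma_u\gamma_*^io$ for $0\le i\le m$, and take $Y$ large. The increments of $h$ along edges are bounded, so there are no far exits when $L$ is large. Case 2 of Section 6 therefore does not arise.

The proof of Theorem 4(a) now shows that the process is $\epsilon$-steerable for every $\epsilon>0$. For fixed small $\epsilon$, this persists at a slightly smaller infection rate, where the process survives by Lemma 4.3. The original rate was therefore not critical. $\square$
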